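# Minkowski-type problems in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve three classical inverse problems with $N$ prescribed masses in time nearly linear in $N$ and polylogarithmic in the accuracy: planar semi-discrete optimal transport, the far-field reflector problem, and the reconstruction of a polytope in $\mathbb R^3$ from its facet normals and areas. Source densities are assumed bounded above and below, with no regularity. The algorithm is a Newton-type method that needs only polylogarithmically many steps from a trivial starting point.

## 1. Introduction

De Castro, Mérigot and Thibert [CMT] studied intersections of confocal paraboloids in order to solve large instances of the far-field reflector problem. They placed it beside two other *Minkowski-type problems*: Minkowski's own problem, and the prescription of the masses of power cells [AHA], now called semi-discrete optimal transport. In each, one seeks $N$ weights such that the cells of a diagram have given masses. We show that, up to logarithmic factors, finding the weights costs no more in the worst case than computing one diagram.

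### Previous results

- Coordinate methods [OP, CKO] come with bounds of order $N^3/\varepsilon$ on the number of steps. The quasi-Newton method of [CMT] has no complexity bound.
- Kitagawa, Mérigot and Thibert [KMT] proved global linear convergence of a damped Newton method. They point out that their rate degrades as $N$ grows, and leave its control for large $N$ open.
- For arbitrary source densities, Agarwal, Raghvendra, Shirzadian and Yao solve semi-discrete transport in time $N^{O(d)}\log(1/\varepsilon)$ [A1], and in time $O(N^4\log N\log(1/\varepsilon))$ in the plane [A2]. Their nearly linear algorithm for norm costs [A1] has a factor $\varepsilon^{-O(d)}$.
- Gritzmann and Hufnagel [GH] proved that Minkowski reconstruction takes polynomial time in fixed dimension and is #P-hard in variable dimension.
- General cutting-plane methods [LSW] apply to the convex formulations of these problems. Up to logarithms, they use $N$ diagrams and $N^3$ further operations.

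To our knowledge, no subquadratic algorithm with polylogarithmic dependence on $\varepsilon$ was known for any of the three problems, even with a uniform source.

### New results

We count operations on a real RAM with constant-degree algebraic primitives, $\exp$, $\log$ and $\arctan$. The algorithms are randomized and always correct, and times are expected times. Throughout, $N\ge2$, $0<\varepsilon<1/2$, and $\nu\in\mathbb R^N$ is a probability vector.

Let $\rho_0$ be the uniform probability measure on a domain $\Omega$. A *source* is a probability measure $\rho$ with $a\rho_0\le\rho\le b\rho_0$ for given $a,b>0$. Put $\kappa=b/a$. As in [A1], an oracle returns the $\rho$-mass of a region of constant complexity.

**Theorem 1 (optimal transport).** *Let $\Omega\subset\mathbb R^d$, $d\geq 2$, be a convex polytope with $O(N)$ facets, lying between the balls of radii $1$ and $R$ about $0$. Let $y_1,\dots,y_N\in\mathbb R^d$ be distinct, and let $\Lambda$ be the ratio of their largest to their smallest distance. Define the power cells*
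$$V_i(\psi)=\{x\in\Omega:\ \langle x,y_i\rangle-\psi_i\ge\langle x,y_j\rangle-\psi_j\ \ \forall j\}.$$
*One can find $\psi$ with $\sum_i|\rho(V_i(\psi))-\nu_i|\le\varepsilon$:*

*(a) in $O\big(d^3\log^2(dR\Lambda/\varepsilon)\log(1/\varepsilon)\big)$ Newton steps if $\rho=\rho_0$, with an absolute constant;*

*(b) in time $\kappa N^{\lceil d/2\rceil}\operatorname{polylog}(N\kappa R\Lambda/\varepsilon)$ for every source, if $d$ is fixed.*

**Theorem 2 (far-field reflector).** *Let $y_1,\dots,y_N\in S^2$ be distinct and $\Lambda=2/\min_{i\ne j}|y_i-y_j|$. Let $\Omega$ be $S^2$, or a closed hemisphere with no $y_i$ in its interior. For focal distances $\lambda_i>0$, let $V_i$ be the set of $u\in\Omega$ at which $j=i$ minimizes $\lambda_j/(1-\langle u,y_j\rangle)$. One can find $\lambda$ with $\sum_i|\rho(V_i)-\nu_i|\le\varepsilon$ in time $\kappa N\operatorname{polylog}(\kappa\Lambda/\varepsilon)$.*

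The hemisphere is the setting of the experiments in [CMT].

**Theorem 3 (Minkowski's problem).** *Fix $d\ge3$. Let $u_1,\dots,u_N\in S^{d-1}$ satisfy $\sum_i\nu_iu_i=0$. Suppose that all the numbers $\nu_i$, $|u_i-u_j|$ for $i\neq j$, and $\sum_i\nu_i|\langle u_i,e\rangle|$ for $|e|=1$ are at least $1/\Lambda$. In time $N^{\lfloor d/2\rfloor}\operatorname{polylog}(\Lambda/\varepsilon)$ one can construct a polytope whose facet normals are exactly the $u_i$ and whose facet areas satisfy $|A_i-\nu_i|\le\varepsilon\nu_i$.*

In each theorem the power of $N$ is the worst-case size of the resulting diagram or polytope. Unlike [A1, A2], we need a lower bound on the density. Our iteration differs from that of [KMT], and we make no new claim about theirs.

### The idea

Existing analyses of Newton's method take steps so short that no cell vanishes. We let cells vanish. A Brunn–Minkowski inequality bounds each new mass from above by its linear prediction plus a quadratic term. Conservation of mass turns this into a two-sided $\ell^1$ estimate with a constant independent of $N$. Vanished cells are revived with a tiny mass, then regrown together along a homotopy with geometrically increasing steps.

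Brunn–Minkowski inequalities for power cells, and discrete Poincaré inequalities independent of $N$, were used for stability estimates in [MDC].

Products and quotients of vectors are taken coordinatewise.

## 2. The iteration

Consider a set of *states* $X$, each with a mass vector $m(X)\in[0,\infty)^N$. Assume there are unit vectors $v_1,\dots,v_N\in\mathbb R^q$ such that
$$\sum_i m_i(X)v_i=\sum_i\nu_iv_i\qquad\text{for every }X.$$
For Theorems 1 and 2, $q=1$ and $v_i=1$. For Theorem 3, $v_i=u_i$.

Call $\mu\ge0$ *$B$-balanced* if $\|\mu\|_1\le B$ and $\sum_i\mu_iv_iv_i^T\succeq I/B$. These vectors form a convex set $\mathcal B$. Fix $B\ge1$ such that $\nu$ and the mass vector of an initial state lie in $\mathcal B$. A state is *good* if its mass vector is $2B$-balanced. This holds whenever that vector is within $\ell^1$-distance $1/(2B)$ of $\mathcal B$. When $v_i=1$, we take $B=1$ and all states are good.

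Call $f\in\mathbb R^N$ *admissible* at $X$ if $\sum_i m_i(X)f_iv_i=0$. We assume two operations, with constants $K,p\ge1$ and $\Gamma\ge2$.

**(R) Repair.** Given a good $X$ and $0<\sigma<1/2$, it returns $X'$ with
$$\|m(X')-m(X)\|_1\le\sigma,\qquad \min_i m_i(X')\ge(\sigma/\Gamma)^p.$$

**(N) Newton step.** Let $X$ be good, $m=m(X)$, and $\min_i m_i\ge\vartheta$ with $0<\vartheta\le1/3$. Given an admissible $f$ with $\|f\|_\infty\le 1/(K\log(1/\vartheta))$, it returns $X'$ with
$$\|m(X')-m(1+f)\|_1\le K\sum_i m_if_i^2.$$

**Theorem 4.** *A state with $\|m(X)-\nu\|_1\le\varepsilon$ can be reached with $O\big(p^3\log^2(\Gamma/\varepsilon)\log(1/\varepsilon)\big)$ operations, all having $\log(1/\sigma),\log(1/\vartheta)=O(p^2\log(\Gamma/\varepsilon))$. The constants depend only on $B$ and $K$. Each Newton step may use, instead of the requested $f$, any admissible $\tilde f$ with $\|\tilde f-f\|_\infty\le\sigma$, for the $\sigma$ defined below.*

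*Proof.* Constants $C$ depend only on $B,K$. Let $\eta>0$ be sufficiently small in terms of $B,K$. Put
$$\theta=(\eta\varepsilon/\Gamma)^p,\qquad \ell=\log(1/\theta),\qquad n=\lceil p\ell^2/\eta^2\rceil .$$
Define $t$ by $\theta(1+t)^n=1/2$, and put
$$a_k=\theta(1+t)^k,\qquad \sigma=t^2\theta\varepsilon,\qquad\vartheta=(\sigma/\Gamma)^p\leq\theta .$$
We have $\ell/(2n)\le t\le2\ell/n$. Since $\ell\ge p\log(1/\eta)$, it follows that $\log(1/t)\le C\ell$ and $\log(1/\vartheta)\le Cp\ell$. Hence
$$nt^2\le4\eta^2,\qquad t\log(1/\vartheta)\le C\eta^2.\tag{1}$$

**One phase.** Start from a state with residual $r=\|m(X)-\nu\|_1>\varepsilon$. Assume that $r\le2B$ and that $m(X)$ is within $1/(4B)$ of $\mathcal B$.

Repair $X$ with tolerance $\eta\varepsilon$. This gives a state $X^0$ with masses $m^0\ge\theta$. Put
$$g=\nu-m^0,\qquad \mu^k=m^0+(a_k-\theta)g,\qquad \varphi^k=\mu^{k+1}/\mu^k-1 .$$
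Note that $\|g\|_1\le(1+\eta)r$ and $\sum_i g_iv_i=0$.

For $k=0,\dots,n-1$, write $m^k=m(X^k)$ and define $w_k\in\mathbb R^q$ and $f^k$ by
$$\Big(\sum_i m_i^k(1+\varphi_i^k)v_iv_i^T\Big)w_k=-\sum_i m_i^k\varphi_i^kv_i,\qquad 1+f_i^k=(1+\varphi_i^k)(1+\langle w_k,v_i\rangle).\tag{2}$$
This choice makes $f^k$ admissible. Obtain $X^{k+1}$ by a Newton step with $f^k$, followed by a repair with tolerance $\sigma$. The phase returns $X^n$.

**Analysis.** First, $\mu_i^k\ge a_k|g_i|$. If $g_i\ge0$, this follows from $m_i^0\ge\theta\ge\theta g_i$. If $g_i<0$, it follows from $m_i^0\ge|g_i|$ and $a_k\le1/2$. Therefore
$$\mu^k\varphi^k=ta_kg,\qquad\|\varphi^k\|_\infty\le t.\tag{3}$$

Define
$$Z_i^k=\prod_{j<k}(1+\langle w_j,v_i\rangle),\qquad \zeta_k=\|Z^k-1\|_\infty,\qquad e^k=m^k-Z^k\mu^k.$$
We prove by induction that
$$\zeta_k\le\eta\,(\exp(8Br)-1),\qquad\|e^k\|_1\le\eta a_kr.\tag{4}$$
Both left sides vanish for $k=0$.

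Assume (4) for all indices $j\le k$. For these indices $\zeta_j\le C\eta r\le1/2$ and
$$\|m^j-\mu^j\|_1\le C\eta r.\tag{5}$$
As $\mu^j$ is a convex combination of $m^0$ and $\nu$, the state $X^j$ is good. The matrix in (2) is thus at least $I/(4B)$. By (3),
$$\sum_i m_i^j\varphi_i^jv_i=ta_j\sum_i(Z_i^j-1)g_iv_i+\sum_i e_i^j\varphi_i^jv_i,$$
so $|w_j|\le8B(\zeta_j+\eta)ta_jr$. Since $\zeta_{j+1}\le\zeta_j+2|w_j|$, we get
$$\zeta_{j+1}+\eta\le(\zeta_j+\eta)(1+16Bta_jr).$$
As $\sum_{j<n}ta_j=a_n-a_0\le1/2$, this proves the first half of (4) for $k+1$.

We also have $|w_j|\le ta_jr$, so $\|f^j\|_\infty\le Ct$. By (1), the Newton step is allowed. Moreover,
$$\sum_i m_i^j(f_i^j)^2\le2t\,\|m^j\varphi^j\|_1+C|w_j|^2\le Ct^2a_jr.$$
Since $\sigma\le t^2a_jr$, the error $\xi^j=m^{j+1}-m^j(1+f^j)$ satisfies
$$\|\xi^j\|_1\le Ct^2a_jr.$$
This includes the effects of the repair and of replacing $f^j$ by $\tilde f^j$.

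Now $e^{j+1}=(1+f^j)e^j+\xi^j$, and by (3)
$$0<\prod_{l=j+1}^k(1+f^l)=\frac{Z^{k+1}\mu^{k+1}}{Z^{j+1}\mu^{j+1}}\le\frac{4a_{k+1}}{a_{j+1}}.$$
Thus an error made at step $j$ is amplified by at most $4a_{k+1}/a_{j+1}$, while its size is proportional to $a_j$. Summing and using (1),
$$\|e^{k+1}\|_1\le Cnt^2a_{k+1}r\le C\eta^2a_{k+1}r\le\eta a_{k+1}r.$$
The same estimate applies just before the last repair, so that repair is applied to a good state. This completes the induction.

Finally, $\|\mu^n-\nu\|_1=(\tfrac12+\theta)\|g\|_1$. By (5), the phase reduces the residual to at most $3r/4$ and increases the distance to $\mathcal B$ by at most $C\eta r$. Initially that distance is $0$ and $r\le2B$. The increases sum to at most $8BC\eta\le1/(4B)$, so the assumptions hold in every phase. After $O(\log(1/\varepsilon))$ phases we are done. ∎

The Newton systems are solved with the following consequence of fast Laplacian solvers, which originate with Spielman and Teng.

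**Lemma 5.** *Let $S,G$ be symmetric $N\times N$ matrices with at most $M$ nonzero entries. Suppose $S$ is positive definite and diagonally dominant, with nonpositive off-diagonal entries. Suppose the nonzero eigenvalues of $S^{-1}G$ have modulus in $[c,C]$, for positive constants $c,C$. Given $b\in\operatorname{range}G$ and $0<\xi<1/2$, one can find $z$ with $|Gz-b|\le\xi|b|$ in time $O(M\log^3N\,\log(\operatorname{cond}(S)/\xi))$.*

*Proof.* The matrix $S$ is a connected graph Laplacian with one row and column deleted. Kyng and Sachdeva [KS] construct in time $O(M\log^3N)$ a symmetric $\tilde S$ whose inverse can be applied in that time, and which satisfies $S/2\preceq\tilde S\preceq3S/2$ with high probability.

The matrix $T=\tilde S^{-1}G$ is self-adjoint for the $\tilde S$-inner product. By the min–max principle, its nonzero eigenvalues have modulus in $[c/2,2C]$. Hence the iteration
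$$z\leftarrow z-(2C)^{-2}\,T(Tz-\tilde S^{-1}b),$$
started at $0$, shrinks the $\tilde S$-norm of $Tz-\tilde S^{-1}b\in\operatorname{range}T$ by a constant factor at each step. Check the final residual and repeat on failure. ∎

For a connected Laplacian $L$, we apply this with $S=G$ obtained by deleting a row and column. Then $\operatorname{cond}(S)\le N\lambda_{\max}(L)/\lambda_2(L)$.

An approximate solution of any Newton system below is an exact solution for a nearby admissible $\tilde f$. By the last sentence of Theorem 4, a residual of order $\sigma\vartheta$ suffices. So it is enough to prove (N) for exact solutions and to bound the condition numbers polynomially.

## 3. Optimal transport from the uniform measure

Translating and scaling the $y_i$ does not change the family of diagrams. So assume $|y_i|\le1/2$ and $|y_i-y_j|\ge1/(2\Lambda)$. The states are the vectors $\psi$, and $m_i(\psi)=\rho_0(V_i(\psi))$.

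The inequalities defining a cell are jointly linear in $(x,\psi)$. Hence, for $0\le\beta\le1$,
$$V_i((1-\beta)\psi+\beta\psi')\supset(1-\beta)V_i(\psi)+\beta V_i(\psi').\tag{6}$$
By the Brunn–Minkowski inequality, $m_i$ is log-concave on $\mathbb R^N$.

**Newton step.** Where all masses are positive, $m$ is differentiable and $Dm=-L$ [KMT]. Here $L$ is the graph Laplacian with weights
$$w_{ij}=\frac{\operatorname{vol}_{d-1}(V_i\cap V_j)}{|\Omega|\,|y_i-y_j|}.$$
The graph is connected. Solve $-L\delta=mf$ and move to $\psi+\delta$. For $\|f\|_\infty\le1$, log-concavity gives
$$m_i(\psi+\delta)\le m_i\exp(f_i)\le m_i(1+f_i+f_i^2).$$
The entries of $m(\psi+\delta)-m(1+f)$ sum to zero, so its $\ell^1$ norm is twice that of its positive part. Thus
$$\|m(\psi+\delta)-m(1+f)\|_1\le2\sum_i m_if_i^2,\tag{7}$$
which is (N) with $K=2$.

**Repair.** Let $\phi(x)=\max_j(\langle x,y_j\rangle-\psi_j)$ and $\hat\psi_i=\max_{x\in\Omega}(\langle x,y_i\rangle-\phi(x))$. The weights $\hat\psi\le\psi$ define the same envelope $\phi$ on $\Omega$. Their cells are nonempty and contain the old cells, so the masses are unchanged.

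The weights $\psi_i^0=|y_i|^2/2$ give the Voronoi diagram, whose $i$th cell contains the ball of radius $1/(4\Lambda)$ about $y_i$. Return $\psi'=(1-\beta)\hat\psi+\beta\psi^0$ with $\beta=\sigma/(2d)$. By (6),
$$m_i(\psi')\ge(1-\beta)^dm_i(\psi),\qquad m_i(\psi')\ge\big(\beta/(4R\Lambda)\big)^d.$$
The first inequality gives $\|m(\psi')-m(\psi)\|_1\le2d\beta=\sigma$. So (R) holds with $p=d$ and $\Gamma=8dR\Lambda$. Theorem 4 now proves Theorem 1(a).

**Cost for fixed $d$.** The epigraph of $\phi$ over $\Omega$ is an intersection of $O(N)$ half-spaces in $\mathbb R^{d+1}$. It can be constructed and its faces triangulated in time $O(N\log N+N^{\lceil d/2\rceil})$ [Ch]. This yields $m$ and $L$.

Each $\hat\psi_i$ is the maximum of a linear function on this polyhedron. It costs $O(\log N)$ after preprocessing if $d=2$ [DK], and $O(N)$ if $d\ge3$ [Me].

The weights $w_{ij}$ are at most $CR^{d-1}\Lambda$. If $m\ge\vartheta$, the relative isoperimetric inequality in the convex set $\Omega$ shows that every cut has weight at least $c\vartheta/R$. A unit vector with zero sum has a gap of at least $N^{-3/2}$ between two consecutive sorted entries. Hence $\lambda_2(L)\ge c\vartheta/(RN^3)$, and Lemma 5 applies. This proves Theorem 1(b) for $\rho=\rho_0$.

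## 4. The reflector with a uniform source

In this section $c,C$ are absolute constants. Note that $N\le C\Lambda^2$ and $-y_i\in\Omega$. The states are the vectors $s=\sqrt\lambda$. Since $2(1-\langle u,y\rangle)=|u-y|^2$, the cell $V_i(s)$ is the part of $\Omega$ where $i$ attains
$$\phi(u)=\max_j|u-y_j|/s_j .$$
Put $m_i(s)=\rho_0(V_i(s))$ and $E_{ij}=V_i\cap V_j$.

### 4.1 Geometry

Fix $i$, and let $x\in\mathbb R^2$ be the stereographic projection of $u$ from $y_i$. Then $|u-y_i|=2(1+|x|^2)^{-1/2}$, and the area element is $4(1+|x|^2)^{-2}dx$. The image $D$ of $\Omega$ is a plane, half-plane or disc. If $x_j$ is the image of $y_j$, $j\neq i$, then
$$G_j(x):=\frac{|u-y_j|}{|u-y_i|}=\frac{|x-x_j|}{\sqrt{1+|x_j|^2}}.$$
Put $G_i=1$. Each $G_j$ is convex and $1$-Lipschitz. As in [CMT], the cell becomes an intersection of discs:
$$Q_i(s)=\{x\in D:\ s_iG_j(x)\le s_j\ \ \forall j\}.$$

Since the chart is conformal, the spherical gradient of $\log G_j$ has norm
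$$\gamma_{ij}(u)=\frac{|y_i-y_j|}{|u-y_i|\,|u-y_j|}\ge\frac1{2\Lambda}.$$
Its level sets are circles, of length at most $2\pi$. The coarea formula gives
$$\rho_0\{|\log G_j-\alpha|\le\tau\}\le4\Lambda\tau\qquad(\alpha\in\mathbb R,\ j\ne i).\tag{8}$$
Summing over pairs $i,j$,
$$\|m(s)-m(s')\|_1\le CN^2\Lambda\,\|\log s-\log s'\|_\infty.\tag{9}$$

For $b=(b_j)_{j\neq i}$, let $M_i(b)$ be the $\rho_0$-measure of $\{x\in D:G_j\le b_j\ \forall j\ne i\}$. Thus $m_i(s)=M_i(b)$ at $b_j=s_j/s_i$.

Borell's theorem [Bo] says that if a planar measure $\mu$ has density $h$ with $h^{-1/4}$ convex, then for convex sets $Q,Q'$
$$\mu((1-\beta)Q+\beta Q')^{-1/2}\le(1-\beta)\mu(Q)^{-1/2}+\beta\mu(Q')^{-1/2}.$$
It applies here because $\sqrt{1+|x|^2}$ is convex. As the $G_j$ and $D$ are convex,
$$b\mapsto M_i(b)^{-1/2}\ \text{ is convex.}\tag{10}$$

Suppose all masses are positive. The circles $\{G_j=s_j/s_i\}$ have distinct centres. None equals $\partial D$, for otherwise cell $i$ or cell $j$ would be null. So $M_i$ is differentiable at this $b$, with first variation
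$$b_j\,\partial_jM_i=w_{ij}:=\frac1{|\Omega|}\int_{E_{ij}}\gamma_{ij}^{-1}.$$
Let $L$ be the Laplacian with these symmetric weights, and write $\|z\|_m^2=\sum_i m_iz_i^2$.

**Lemma 6.** *If $\sum_i m_iz_i=0$, then $\|z\|_m^2\le C\,z^TLz$.*

*Proof.* The spherical Laplacian of $\log|u-y_i|$ is $-1/2$ away from $y_i$, and $y_i$ is not in cell $i$. Apply the divergence theorem to each cell of the diagram on the whole sphere, and sum. The integrals of the $\gamma_{ij}$ over all edges add up to $2\pi$. Restricting to $\Omega$ gives $\sum_{i<j}\int_{E_{ij}}\gamma_{ij}\le2\pi$.

Now apply the two-dimensional Sobolev–Poincaré inequality $BV(\Omega)\subset L^2(\Omega)$ to the function equal to $z_i$ on $V_i$. With Cauchy–Schwarz, it gives
$$\|z\|_m\le C\sum_{i<j}|z_i-z_j|\operatorname{length}(E_{ij})\le C\,(z^TLz)^{1/2}\Big(\sum_{i<j}\int_{E_{ij}}\gamma_{ij}\Big)^{1/2}.\qquad∎$$

### 4.2 Newton step

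Solve $-Lz=mf$ with $\sum_i m_iz_i=0$, and move to $s'=s(1+z)$. Lemma 6 gives $\|z\|_m\le C\|f\|_m$.

The matrices $P_\tau=\exp(-\tau\operatorname{diag}(m)^{-1}L)$ are stochastic, and $z=-\int_0^\infty P_\tau f\,d\tau$. Lemma 6 and $m\ge\vartheta$ give
$$\|P_\tau f\|_\infty\le\min(1,\vartheta^{-1/2}e^{-c\tau})\,\|f\|_\infty .$$
Hence $\|z\|_\infty\le C\log(1/\vartheta)\|f\|_\infty$. For a large absolute $K$, the hypothesis of (N) therefore gives $|z_i|,|f_i|\le1/2$.

The ratio $b_j=s_j/s_i$ changes by $b_j(z_j-z_i)/(1+z_i)$. The linearized change in $M_i$ is thus
$$\sum_j w_{ij}\frac{z_j-z_i}{1+z_i}=\frac{m_if_i}{1+z_i}.$$
The tangent inequality for (10) yields
$$m_i(s')\le m_i\Big(1-\frac{f_i}{2(1+z_i)}\Big)^{-2}\le m_i\big(1+f_i+Cf_i^2+C|f_iz_i|\big).$$
As in (7), conservation of mass gives
$$\|m(s')-m(1+f)\|_1\le C\|f\|_m^2+C\|f\|_m\|z\|_m\le C\|f\|_m^2 .$$
This is (N). Also $\lambda_2(L)\ge c\vartheta$ and $w_{ij}\le C\Lambda$, so Lemma 5 applies.

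### 4.3 Repair

Rescale and relabel so that $s_1=\min_i s_i=1$. We make three changes.

1. *Replace $s_i$ by $\min(s_i,T)$, where $T=C/\sigma$.* Where $|u-y_1|>2/T$, no modified index attains $\phi$, before or after the change. So $m$ changes by at most $\sigma/3$.

2. *Replace $s_i$ by $\hat s_i=\max_{u\in\Omega}|u-y_i|/\phi(u)$.* As in Section 3, $\phi$ and $m$ are unchanged, and all cells become nonempty. Testing $u=-y_i$ shows that $1\le\hat s_i\le s_i\le T$.

3. *Return $s'=\hat s+\beta\mathbf 1$, where $\beta=c\sigma/(N^2\Lambda)$.* By (9), $m$ changes by at most $\sigma/3$.

We now bound the new masses from below. Each $V_i(\hat s)$ contains a point with $|u-y_i|\ge1/\Lambda$. For $i=1$, take $-y_1$. For $i\ne1$, any point of the cell works, because $|u-y_i|\ge|u-y_1|$ there. In the $i$th chart this point is some $\hat x$ with $|\hat x|\le2\Lambda$. Convexity of $D$ and of the $G_j$ gives
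$$Q_i(s')\supset\frac{\hat s_i\,\hat x+\beta\,Q_i(\mathbf 1)}{\hat s_i+\beta}.$$
The cell $V_i(\mathbf 1)$ contains $\Omega\cap\{|u+y_i|\le1/\Lambda\}$. The image of this set lies in the unit disc and has area at least $c\Lambda^{-2}$. On the disc of radius $2\Lambda$ the density is at least $c\Lambda^{-4}$. Hence
$$m_i(s')\ge c(\beta/T)^2\Lambda^{-6}\ge2(\sigma/\Gamma)^4,\qquad\text{with }\Gamma=C\Lambda^4 .$$
By (9), computing $\hat s$ only to relative accuracy $c(\sigma/\Gamma)^4/(N^2\Lambda)$ still gives (R) with $p=4$.

### 4.4 Cost

After stereographic projection from a generic point, the diagram is that of the upper envelope of $N$ quadratic polynomials. By the complexity theorem of [CMT], the diagram of any $k$ of them has $O(k)$ vertices, edges and faces.

For bivariate algebraic functions of constant complexity with this property, the envelope can be computed in expected time $O(N\log^2N)$ [K+, Section 6, with a constant number of levels]. Degeneracies are handled by symbolic perturbation. We clip the diagram to $\Omega$ and prepare it for point location. The $m_i$ are given by the Gauss–Bonnet formula. The $w_{ij}$ are elementary integrals, because $\gamma_{ij}^{-1}$ is an affine function of $u$ on $E_{ij}$.

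Finally, $1/\hat s_i$ is the minimum of $\max_jG_j(x)/s_j$ over $D\cap\{|x|\le2\Lambda\}$. This function is convex, $1$-Lipschitz and at least $1/T$, and the domain contains a disc of radius $c$. One point location gives its value and a subgradient. So the planar ellipsoid method reaches the required accuracy with $O(\log(\Lambda/\sigma))$ point locations for each $i$.

Both operations therefore take nearly linear time. Theorem 4 proves Theorem 2 for $\rho=\rho_0$.

## 5. General sources

We reduce a general source to a sequence of uniform problems. The method is mirror descent under relative smoothness [BBT, LFN], with the uniform problem as the reference function.

In both settings the cells maximize $c_i(x)-\psi_i$. For transport, $c_i(x)=\langle x,y_i\rangle$. For the reflector, $c_i(u)=\log|u-y_i|$ and $\psi=\log s$, and we set $R=1$. Let $i_\psi(x)$ be the maximizing index, and put
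$$F_\rho(\psi)=\int\max_j(c_j-\psi_j)\,d\rho,\qquad m_i^\rho(\psi)=\rho(V_i(\psi)).$$
Then $F_\rho$ is convex with gradient $-m^\rho$. Its Bregman divergence is
$$\begin{aligned}D_\rho(\psi',\psi)&=F_\rho(\psi')-F_\rho(\psi)+\langle m^\rho(\psi),\psi'-\psi\rangle\\&=\int\Big[\max_j(c_j-\psi_j')-(c_{i_\psi}-\psi'_{i_\psi})\Big]d\rho .\end{aligned}\tag{11}$$
The integrand is nonnegative and does not depend on $\rho$. Writing $D$ and $m$ for the case $\rho=\rho_0$, we get
$$aD\le D_\rho\le bD.\tag{12}$$

At the cost of an error $\varepsilon/2$, assume $\nu_i\ge\varepsilon/(4N)$. Then $\Phi=F_\rho+\langle\nu,\cdot\rangle$ is coercive modulo constants. It has a minimizer $\psi^*$, and $m^\rho(\psi^*)=\nu$.

**One round.** Given $\psi$, the vector
$$\nu'=m(\psi)+\big(\nu-m^\rho(\psi)\big)/b$$
is a probability vector, because $m^\rho\le bm$. Use the uniform algorithm, followed by a repair with tolerance $\varepsilon'/2$, to find $\psi^+$ with $m(\psi^+)=\nu'+e$ and $\|e\|_1\le\varepsilon'$. The accuracy $\varepsilon'<\varepsilon$ is chosen below. The first round starts from any state repaired with the same tolerance.

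Expanding the definitions gives the two identities
$$\langle\nabla\Phi(\psi)/b+e,\ \psi^+-\psi^*\rangle=D(\psi^*,\psi)-D(\psi^*,\psi^+)-D(\psi^+,\psi),$$
$$\Phi(\psi^+)-\Phi(\psi^*)=\langle\nabla\Phi(\psi),\psi^+-\psi^*\rangle+D_\rho(\psi^+,\psi)-D_\rho(\psi^*,\psi).$$
The left side of the second is nonnegative. Combining them with (12) yields
$$D(\psi^*,\psi^+)\le(1-1/\kappa)\,D(\psi^*,\psi)+\langle e,\psi^*-\psi^+\rangle.\tag{13}$$

**Accumulated error.** Write $\operatorname{osc}\psi=\max_i\psi_i-\min_i\psi_i$, and suppose $m(\psi)\ge\vartheta>0$. For transport, $\operatorname{osc}\psi\le R$ because all cells are nonempty. For the reflector, $V_i\subset\{|u-y_j|\le2s_j/s_i\}$ for every $j$, so $\operatorname{osc}\psi\le C\log(2/\vartheta)$.

This applies to $\psi^*$ and to every iterate. Hence
$$\operatorname{osc}(\psi^*-\psi)\le\omega:=C\big(R+\log(N\kappa\Lambda/\varepsilon')\big)$$
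throughout. By (11), $D(\psi^*,\psi)\le\omega$ initially. Since $\sum_i e_i=0$, the last term of (13) is at most $\varepsilon'\omega$. After $\lceil\kappa\log(1/\varepsilon')\rceil$ rounds,
$$D(\psi^*,\psi)\le2\kappa\varepsilon'\omega .$$

**Conclusion.** For $i\ne j$ and any $\alpha$ we have $\rho_0\{|c_i-c_j-\alpha|\le\tau\}\le W\tau$, with $W=CR^{d-1}\Lambda$. This is a slab estimate for transport, and (8) for the reflector. Split the set $\{i_\psi\ne i_{\psi^*}\}$ according to whether the integrand of $D(\psi^*,\psi)$ exceeds $\tau$. This gives
$$\rho_0\{i_\psi\ne i_{\psi^*}\}\le D(\psi^*,\psi)/\tau+N^2W\tau .$$
Optimizing $\tau$ and using $b\le\kappa$,
$$\|m^\rho(\psi)-\nu\|_1\le4\kappa N\sqrt{2W\kappa\varepsilon'\omega}.$$
This is at most $\varepsilon/2$ when $\varepsilon'$ is a sufficiently large fixed power of $\varepsilon/(N\kappa R\Lambda)$. Each round needs one uniform solve and one evaluation of $m^\rho$, obtained by cutting the diagram into pieces of constant complexity. This proves Theorems 1 and 2. ∎

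## 6. Minkowski's problem

Constants now depend only on $d$. Put $P(h)=\{x:\langle x,u_i\rangle\le h_i\ \forall i\}$. Let $F_i(h)$ be its intersection with the $i$th hyperplane, and $A_i(h)=\operatorname{vol}_{d-1}F_i(h)$.

The states are the $h$ for which $P(h)$ has nonempty interior, and $m=A$. The conservation law is $\sum_i A_iu_i=0$. As in (6),
$$F_i(h+h')\supset F_i(h)+F_i(h'),\tag{14}$$
and each $A_i$ is log-concave. Total area is not conserved, so (N) will need an additional argument.

### 6.1 Normalization and repair

A linear map $T$ with $\det T>0$ acts on the area vectors $A_iu_i$ by $(\det T)T^{-T}$, and every matrix of positive determinant has this form. Relative area errors are preserved. So we may apply any such matrix to the vectors $\nu_iu_i$.

Let $\mathcal Z=\sum_i[-\nu_iu_i,\nu_iu_i]$. For $k=1,\dots,d$, choose a unit vector $e_k\perp z_1,\dots,z_{k-1}$ and a point $z_k\in\mathcal Z$ maximizing $\langle e_k,\cdot\rangle$. This takes time $O(N)$. If $\sum_k t_kz_k\in\mathcal Z$, pairing with $e_k$ gives $|t_k|\le1+\sum_{j>k}|t_j|$.

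Consequently, the matrix sending the $z_k$ to the standard basis maps $\mathcal Z$ between the unit cross-polytope and $[-2^d,2^d]^d$. Its condition number is at most $C\Lambda$. Apply it, with a sign change if needed, and rescale so that $\sum_i\nu_i=1$. The new data satisfy
$$\sum_i\nu_i|\langle u_i,e\rangle|\ge c|e|\ \ \forall e,\qquad|u_i-u_j|\ge c\Lambda^{-2},\qquad\nu_i\ge c/\Lambda .$$
It now suffices to reach $\ell^1$ error $c\varepsilon/\Lambda$.

Start from $h=\mathbf 1$. The polytope $P(\mathbf 1)$ contains the unit ball. Its points satisfy $c|x|\le2\sum_i\nu_i\langle u_i,x\rangle_+\le2$. Recall that the projection of $P(h)$ along a unit vector $e$ has volume $\frac12\sum_i A_i|\langle u_i,e\rangle|$. By Cauchy–Schwarz, $A(\mathbf 1)$ and $\nu$ are therefore $B$-balanced for some $B=B(d)$.

For a good state, all these projections have volume in $[c,C]$. So does each product of $d-1$ semi-axes of the John ellipsoid, and hence so does each semi-axis. After moving the centroid to $0$, we may thus assume that **$P$ lies between the balls of radii $c$ and $C$ about $0$.**

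To repair, put $\hat h_i=\max_{x\in P}\langle x,u_i\rangle$ and return $h'=\hat h+\beta\mathbf 1$. The facet $F_i(\mathbf 1)$ contains a $(d-1)$-ball of radius $\min_{j\ne i}|u_i-u_j|/2$ about $u_i$. By (14),
$$A_i(h')\ge\max\{A_i(h),\,(c\beta\Lambda^{-2})^{d-1}\}.$$
Also $P(h')\subset(1+C\beta)P$, so the total area grows by at most $C\beta$. Taking $\beta=c\sigma$ gives (R) with $p=d-1$ and $\Gamma=C\Lambda^2$.

### 6.2 A spectral gap

Let $h$ be good with all $A_i>0$, so that $c\le h_i\le C$. The Jacobian $J=DA(h)$ is the Hessian of the volume. It is symmetric, with the classical formulas
$$J_{ij}=\frac{\operatorname{vol}_{d-2}(F_i\cap F_j)}{\sin\angle(u_i,u_j)}\ \text{ for adjacent facets},\qquad Jh=(d-1)A .$$
The other off-diagonal entries vanish. The translation vectors $(\langle a,u_i\rangle)_i$, $a\in\mathbb R^d$, lie in its kernel.

The next lemma is a form of the weak stability theorem of Shenfeld and van Handel [SvH, Theorem 6.1], whose method is due to Kolesnikov and Milman [KM]. We give the proof to show that the constant is uniform.

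**Lemma 7.** *If $\sum_i A_i\delta_i=0$, then $\delta^TJ\delta\le-c\min_a\sum_i A_i(\delta_i-\langle a,u_i\rangle)^2$.*

*Proof.* First let $Q$ be a smooth, positively curved convex body between the balls of radii $c$ and $C$. Write $n$ for its normal, $\mathrm{II}$ for its second fundamental form, $H=\operatorname{tr}\mathrm{II}$, and $S_Q$ for its surface area measure. Let $g$ be smooth on $S^{d-1}$ with $\int g\,dS_Q=0$, and put $\Psi=g\circ n$. The second variation of volume, written as a mixed volume, is [Co]
$$\mathcal Q(g):=d(d-1)\,V(g,g,Q,\dots,Q)=\int_{\partial Q}H\Psi^2-\langle\mathrm{II}^{-1}\nabla\Psi,\nabla\Psi\rangle .$$
Let $U$ be harmonic in $Q$ with $\partial_nU=\Psi$, and let $Y$ be its tangential gradient on $\partial Q$. Reilly's formula and completion of the square give
$$-\int_Q|\nabla^2U|^2=\int_{\partial Q}H\Psi^2+\mathrm{II}(Y,Y)-2\langle\nabla\Psi,Y\rangle\ \ge\ \mathcal Q(g).$$

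For a function $w$ with mean zero on $Q$, the divergence theorem and the Poincaré inequality for convex sets give
$$c\int_{\partial Q}w^2\le\int_Q\operatorname{div}(w^2x)\le C\int_Q|\nabla w|^2.$$
Apply this to the components of $\nabla U-a$, where $a$ is the mean of $\nabla U$. Since $\Psi-\langle a,n\rangle=\langle\nabla U-a,n\rangle$,
$$\min_a\int(g-\langle a,\cdot\rangle)^2\,dS_Q\le-C\,\mathcal Q(g).\tag{15}$$

Mixed volumes are continuous and surface area measures are weakly continuous. So (15) extends by smooth approximation to $Q=P$ and to every difference $g$ of support functions with $\int g\,dS_P=0$. In the approximation we subtract constants tending to $0$ to keep the mean zero.

For $\tau$ in a short interval $(0,\tau_0]$, the polytopes $P(h+\tau\delta)$ have a common normal fan and their vertices move affinely. So their support functions are $h_P+\tau g$ for such a $g$, with $g(u_i)=\delta_i$. Differentiating the volume twice at $\tau=0^+$ gives $\mathcal Q(g)=\delta^TJ\delta$. Now (15) is the claim. ∎

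Let $\mathsf D=\operatorname{diag}(A_i/h_i)$. The matrix $\mathsf D^{-1}J$ is self-adjoint for the $\mathsf D$-inner product. It has eigenvalue $d-1$ on $h$ and eigenvalue $0$ on translations. By Lemma 7, all its other eigenvalues are at most $-c$.

### 6.3 Newton step

Let $f$ be admissible and put $F^2=\sum_i A_if_i^2$. By the spectral gap, $J\delta=Af$ has a solution with
$$\sum_i A_i\delta_i^2\le CF^2.$$
Move to $h+\delta$. Any other solution gives a translate of the same polytope.

For $0\le\tau\le1$ write $A_i(\tau)=A_i(h+\tau\delta)$ and $v(\tau)=\operatorname{vol}P(h+\tau\delta)$. Log-concavity gives $A_i(\tau)\le A_i\exp(\tau f_i)$. Hence
$$e_i(\tau):=A_i(1+\tau f_i+f_i^2)-A_i(\tau)\in[0,3A_i].$$
Put $E=\sup_\tau\sum_i e_i(\tau)$.

As long as $v>0$, we have $v'(\tau)=\sum_i\delta_iA_i(\tau)$, so $|v'|\le CF\le C\|f\|_\infty$. For large $K$, the volume therefore stays positive on $[0,1]$. Write $v'(\tau)=\langle A,\delta\rangle+r(\tau)$. By Cauchy–Schwarz and $e_i^2\le3A_ie_i$,
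$$|r(\tau)|\le\sum_i|\delta_i|\big(2A_i|f_i|+e_i(\tau)\big)\le CF(F+\sqrt E).\tag{16}$$

The cone formula $d\cdot v(\tau)=\sum_i(h_i+\tau\delta_i)A_i(\tau)$ gives
$$\sum_i h_iA_i(\tau)=d\cdot v(0)+(d-1)\tau\langle A,\delta\rangle+d\int_0^\tau r-\tau r(\tau).$$
On the other hand, $Jh=(d-1)A$ and $J\delta=Af$ give
$$\sum_i h_iA_i(1+\tau f_i)=d\cdot v(0)+(d-1)\tau\langle A,\delta\rangle .$$
Subtracting,
$$\sum_i h_ie_i(\tau)=\sum_i h_iA_if_i^2-d\int_0^\tau r+\tau r(\tau).$$
By (16) and $h_i\ge c$, we get $E\le CF^2+CF\sqrt E$, and so $E\le CF^2$. Therefore
$$\|A(h+\delta)-A(1+f)\|_1\le F^2+E\le CF^2,$$
which is (N).

### 6.4 Cost

The polytope, its centroid, $A$ and $J$ are computed in time $O(N\log N+N^{\lfloor d/2\rfloor})$ [Ch]. The $\hat h_i$ are computed within the same bound, by [DK] for $d=3$ and by [Me] for $d\ge4$.

The matrix $J$ is indefinite, but we can precondition it with $S=d\,\mathsf D-J\succeq\mathsf D$. With $\mathsf H=\operatorname{diag}(h)$, the matrix $\mathsf HS\mathsf H$ has nonpositive off-diagonal entries and row sums $h_iA_i>0$. An eigenvalue $\lambda$ of $\mathsf D^{-1}J$ gives the eigenvalue $\lambda/(d-\lambda)$ of $S^{-1}J$. The nonzero ones thus have modulus in $[c,d-1]$.

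A common point $x$ of two adjacent facets satisfies $\langle x,u_i+u_j\rangle\ge c$. So $|u_i+u_j|\ge c$ and $\sin\angle(u_i,u_j)\ge c\Lambda^{-2}$. The condition number of $\mathsf HS\mathsf H$ is therefore polynomial in $N$, $\Lambda$ and $1/\vartheta$.

Lemma 5, applied to $\mathsf HS\mathsf H$ and $\mathsf HJ\mathsf H$, solves the Newton system in time nearly linear in the number of ridges. Since $N\le\Lambda$, Theorem 4 proves Theorem 3. ∎

## References

- **[A1]** P. K. Agarwal, S. Raghvendra, P. Shirzadian, K. Yao, *Fast and accurate approximations of the optimal transport in semi-discrete and discrete settings*, SODA 2024; arXiv:2311.02172.
- **[A2]** P. K. Agarwal, S. Raghvendra, P. Shirzadian, K. Yao, *A combinatorial algorithm for the semi-discrete optimal transport problem*, NeurIPS 2024.
- **[AHA]** F. Aurenhammer, F. Hoffmann, B. Aronov, *Minkowski-type theorems and least-squares clustering*, Algorithmica 20 (1998).
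- **[BBT]** H. Bauschke, J. Bolte, M. Teboulle, *A descent lemma beyond Lipschitz gradient continuity*, Math. Oper. Res. 42 (2017).
- **[Bo]** C. Borell, *Convex set functions in d-space*, Period. Math. Hungar. 6 (1975).
- **[Ch]** B. Chazelle, *An optimal convex hull algorithm in any fixed dimension*, Discrete Comput. Geom. 10 (1993).
- **[CKO]** L. Caffarelli, S. Kochengin, V. Oliker, *On the numerical solution of the problem of reflector design with given far-field scattering data*, Contemp. Math. 226 (1999).
- **[CMT]** P. M. M. de Castro, Q. Mérigot, B. Thibert, *Intersection of paraboloids and application to Minkowski-type problems*, arXiv:1403.0062.
- **[Co]** A. Colesanti, *From the Brunn–Minkowski inequality to a class of Poincaré-type inequalities*, Commun. Contemp. Math. 10 (2008).
- **[DK]** D. Dobkin, D. Kirkpatrick, *Determining the separation of preprocessed polyhedra: a unified approach*, ICALP 1990.
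- **[GH]** P. Gritzmann, A. Hufnagel, *On the algorithmic complexity of Minkowski's reconstruction theorem*, J. London Math. Soc. 59 (1999).
- **[K+]** H. Kaplan, W. Mulzer, L. Roditty, P. Seiferth, M. Sharir, *Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications*, Discrete Comput. Geom. 64 (2020); arXiv:1604.03654.
- **[KM]** A. Kolesnikov, E. Milman, *Local $L^p$-Brunn–Minkowski inequalities for $p<1$*, Mem. Amer. Math. Soc. 277 (2022).
- **[KMT]** J. Kitagawa, Q. Mérigot, B. Thibert, *Convergence of a Newton algorithm for semi-discrete optimal transport*, J. Eur. Math. Soc. 21 (2019).
- **[KS]** R. Kyng, S. Sachdeva, *Approximate Gaussian elimination for Laplacians: fast, sparse, and simple*, FOCS 2016.
- **[LFN]** H. Lu, R. Freund, Y. Nesterov, *Relatively smooth convex optimization by first-order methods, and applications*, SIAM J. Optim. 28 (2018).
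- **[LSW]** Y. T. Lee, A. Sidford, S. C.-W. Wong, *A faster cutting plane method and its implications for combinatorial and convex optimization*, FOCS 2015.
- **[MDC]** Q. Mérigot, A. Delalande, F. Chazal, *Quantitative stability of optimal transport maps and linearization of the 2-Wasserstein space*, AISTATS 2020.
- **[Me]** N. Megiddo, *Linear programming in linear time when the dimension is fixed*, J. ACM 31 (1984).
- **[OP]** V. Oliker, L. Prussner, *On the numerical solution of the equation $z_{xx}z_{yy}-z_{xy}^2=f$ and its discretizations, I*, Numer. Math. 54 (1989).
- **[SvH]** Y. Shenfeld, R. van Handel, *The extremals of Minkowski's quadratic inequality*, Duke Math. J. 171 (2022); arXiv:1902.10029.
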